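\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,enumitem,hyperref}

\newtheorem{theoremLetter}{Theorem}
\renewcommand{\thetheoremLetter}{\Alph{theoremLetter}}
\newtheorem{corollaryLetter}[theoremLetter]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{recall}[theorem]{Recollection}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\setlist[enumerate]{label={\upshape(\alph*)},itemsep=1pt}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
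\newcommand{\Sph}{\mathbf{S}}
\newcommand{\Gm}{\widehat{\mathbf{G}}_m}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Otop}{\cO^{\mathrm{top}}}
\newcommand{\Oord}{\cO^{\mathrm{ord}}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\Kone}{\mathrm{K}(1)}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Shb}{\overline{\mathrm{Sh}}}
\newcommand{\TAF}{\mathrm{TAF}}
\newcommand{\Taf}{\mathrm{Taf}}
\newcommand{\taf}{\mathrm{taf}}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Rees}{Rees}
\DeclareMathOperator*{\colim}{colim}

\title{Presentations of $\Kone$-local rings and\\ compactified topological automorphic forms}
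\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Fix any prime $p$. Let $\Sh$ be one of the unitary Shimura stacks of signature $(1,n-1)$ on which Behrens and Lawson constructed topological automorphic forms. We extend their sheaf of $\E_\infty$-rings to the toroidal compactification of $\Sh$, for every $n\geq 2$ and every level prime to $p$, compatibly with the Hecke maps. At neat level the global sections have finitely generated homotopy groups, and their connective cover is an fp-spectrum of type $n$. This follows from a version of Lurie's realisation theorem in which the $p$-divisible group may degenerate along an ordinary divisor. The main tool is a presentation of certain filtered $\Kone$-local $\E_\infty$-algebras by generators and relations.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

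If $E$ is an even, weakly periodic $\E_\infty$-ring, then $\Spf E^0(\mathbf{CP}^\infty)$ is a one-dimensional formal group over $\pi_0E$. A theorem of Lurie \cite{Ell2} gives a partial converse: on a $p$-adic stack carrying a versal one-dimensional $p$-divisible group, the structure sheaf refines to a sheaf $\Otop$ of such rings. For the moduli of elliptic curves, the global sections are the $p$-completion of $\mathrm{TMF}$. Behrens and Lawson \cite{BL} applied the theorem to Shimura stacks of unitary groups of signature $(1,n-1)$. They obtained the spectra $\TAF$ of \emph{topological automorphic forms}, which reach chromatic height $n$.

Lurie's theorem says nothing at the cusps, because the $p$-divisible group does not extend there. For elliptic curves the sheaf extends nevertheless. This was proved by Goerss, Hopkins and Miller (see \cite{Beh}), and with level structures by Hill and Lawson \cite{HL16}. It is how one obtains $\mathrm{Tmf}$, with its finitely generated homotopy groups, and the connective ring $\mathrm{tmf}$. These constructions use that the moduli stack is a curve: the ordinary locus has an affine coarse space, and a neighbourhood of a cusp is described by the Tate curve.

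In signature $(1,n-1)$ the boundary components are proper of dimension $n-2$, and to our knowledge the sheaf has not been extended over them for any $n\geq3$. The closest work that we know treats compact Shimura curves \cite{HL10}, the group $\mathrm{U}(1,1)$ \cite{BL11}, or height~$3$ homology theories without an $\E_\infty$-structure \cite{vBT}.

This article constructs the extension for all $n$ (Corollary~\ref{cor:C}), as a case of a general theorem (Theorem~\ref{thm:B}). The boundary lies in the ordinary locus, so the problem is $\Kone$-local. We approach it with the method that van Nigtevecht \cite{vN} used for the K-theory cochains of H-spaces. One presents an algebra by forcing the formal power operation on each generator to equal a prescribed element, computes the pushout by a flatness argument, and then studies maps out of it through the resulting fibre sequence. A presentation of this kind appeared earlier in Hopkins's description of $\Kone$-local $\mathrm{tmf}$ \cite{Hop}. Gluing in a $\Kone$-local piece along a power operation is also the strategy of Lawson and Naumann \cite{LN}.

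\subsection{A presentation of filtered $\Kone$-local algebras}

Write $K$ for $p$-complete complex K-theory. If $T$ is a $\Kone$-local $K$-algebra, then $\pi_0T$ carries an operation $\theta$, and $\psi(a)=a^p+p\theta(a)$ lifts the Frobenius. Suppose conversely that $A$ is a $p$-complete ring with \'etale coordinates $x_1,\dots,x_d$ and a Frobenius lift $\psi$. To realise $A$, one can take the free algebra on classes $z_i$, adjoin $A$ along $x_i\mapsto z_i$, and impose the relations $\theta z_i=\theta(x_i)$. The difficulty is to do this functorially.

A \emph{chart} is such a ring together with a divisor $x_1\cdots x_r=0$, subject to two conditions: $\psi$ multiplies the divisor by $p$, and $\zeta=d\psi/p$ is invertible on logarithmic differentials. These are essentially the ordinary Frobenius liftings of Mochizuki \cite{Moc}. The ideals $(x_1),\dots,(x_r)$ generate a filtration of $A$. The Witt vectors of the perfection of $A/p$ contain $A$, and they have a canonical lift to a filtered $K$-algebra $\widetilde K_A$. A \emph{realisation} of the chart is a filtered $K$-algebra over $\widetilde K_A$ whose homotopy is the filtered subring $A$. Precise definitions are in \S\ref{ssec:charts}.

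\begin{theoremLetter}\label{thm:A}
Let $p$ be any prime.
\begin{enumerate}
\item Every chart $A$ has a realisation $K_A$ that sits in a pushout of filtered $\Kone$-local $K$-algebras
\[
\begin{tikzcd}[column sep=8em]
F_0 \arrow[r,"y_i\ \mapsto\ \theta z_i-\theta(x_i)"] \arrow[d,"y_i\ \mapsto\ 0"'] & F_1 \arrow[d]\\
K \arrow[r] & K_A.
\end{tikzcd}
\]
Here $F_0$ is free on $y_1,\dots,y_d$, and $F_1$ is a completed ind-\'etale extension of the free algebra on $z_1,\dots,z_d$.
\item The forgetful functor from the $\infty$-category of charts equipped with a realisation to the category of charts is an equivalence.
\end{enumerate}
\end{theoremLetter}

\begin{remark}
On $\pi_{2m}$ of mapping spaces, the relations induce the operator $p^{m-1}\psi-\zeta$; compare the obstruction theory of Goerss and Hopkins \cite{GH}. Without the filtration, $\zeta$ would act on ordinary differentials, and it would degenerate along the divisor. With the filtration, the operator is bijective for $m\geq2$. For $m=1$ it is an Artin--Schreier operator and can have a kernel and a cokernel. These are unchanged by perfection, which is why we work over $\widetilde K_A$.
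\end{remark}

\begin{example}
Take $A=\Z_p[q]^\wedge_p$ with $\psi(q)=q^p$ and the divisor $q=0$. The only relation is $\theta z=0$. The operator $\zeta$ fixes $dq/q$, whereas it sends $dq$ to $q^{p-1}dq$.
\end{example}

\subsection{Extending Lurie's sheaf across the boundary}

Let $\fX$ be a smooth $p$-adic Deligne--Mumford stack with a normal crossings divisor $D$. Let $G$ be a formal group on $\fX$ that has height one along $D$, and that comes from a versal $p$-divisible group away from $D$. The ordinary locus of $\fX\setminus D$ has a canonical Frobenius lift, given by dividing by the canonical subgroup. We speak of a \emph{boundary datum} if this lift extends over $D$ and pulls $D$ back to $pD$; see Definition~\ref{def:datum}. Morphisms of boundary data are allowed to ramify along $D$.

\begin{theoremLetter}\label{thm:B}
There is a hypercomplete \'etale sheaf $\Otop$ of $\E_\infty$-rings on the category of boundary data with the following properties.
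\begin{enumerate}
\item On data with $D=\emptyset$, it is Lurie's sheaf.
\item If $\fX=\Spf A$ is affine, then $\Otop(\fX)$ is even and weakly periodic. Its $\pi_0$ and its formal group are naturally identified with $A$ and $G$.
\item The fibre of $\Otop(\fX)\to\Otop(\fX\setminus D)$ is $\Kone$-local.
\end{enumerate}
\end{theoremLetter}

In \S\ref{sec:taf} we check that the toroidal compactification $\Shb_H$ of a unitary Shimura stack of level $H$ gives a boundary datum. Write $\omega$ for the line bundle of invariant differentials of $G$.

\begin{corollaryLetter}\label{cor:C}
In the setting of Notation~\ref{not:sh}, the sheaf of topological automorphic forms extends to a sheaf of even, weakly periodic $\E_\infty$-rings on the $p$-completion of $\Shb_H$. Let $\Taf_H$ denote its global sections.
\begin{enumerate}
\item There is a map of $\E_\infty$-rings $\Taf_H\to\TAF_H$, natural for the Hecke maps. It is a $\mathrm{K}(h)$-equivalence for every $h\geq2$.
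\item There is a spectral sequence $\mathrm{H}^s(\Shb_H,\omega^{\otimes t})\Rightarrow\pi_{2t-s}\Taf_H$.
\item If $H$ is neat, then each $\pi_k\Taf_H$ is a finitely generated $\Z_p$-module, and $\taf_H=\tau_{\geq0}\Taf_H$ is an fp-spectrum of type $n$.
\end{enumerate}
\end{corollaryLetter}

Here a $p$-complete, bounded below spectrum $X$ is \emph{fp of type $n$} if $\pi_*(W\otimes X)$ is finite for finite $p$-local spectra $W$ of type $n+1$, but not for those of type $n$. Its mod $p$ cohomology is then finitely presented over the Steenrod algebra \cite[\S3]{MR}. Like $\TAF$ itself, our spectra are $p$-complete; we make no claim about integral versions.

\subsection{Conventions and notation}

The prime $p$ is arbitrary. We work with $\infty$-categories, and an algebra in spectra is always an $\E_\infty$-algebra. All $K$-modules are $\Kone$-local, or equivalently $p$-complete, and $\hot$ is the completed tensor product.

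For a ring $A$ we put $\bar A=A/p$. A \emph{$\theta$-algebra} is a $p$-complete, $p$-torsion-free ring with an endomorphism $\psi$ lifting the Frobenius, and we put $\theta(a)=(\psi(a)-a^p)/p$. \emph{Ind-\'etale} means a filtered colimit of \'etale algebras. Formal stacks are $p$-adic, Deligne--Mumford, separated, and smooth of finite type over $\Z_p$.

\section{$\Kone$-local preliminaries}

This section collects the standard facts that we use. We treat power operations and base change in \S\ref{ssec:theta}, filtrations in \S\ref{ssec:fil}, and lifts of perfect rings in \S\ref{ssec:witt}.

\subsection{Power operations and flatness}\label{ssec:theta}

We call a $K$-module $T$ \emph{flat} if $\pi_1T=0$ and $\pi_0T$ is $p$-torsion-free. By completeness, this is equivalent to $\pi_1(T/p)=0$. For spectra, the word `flat' on its own always has this meaning.

\begin{recall}[\cite{McC}, \cite{Hop}, \cite{BF}]\label{rec:theta}
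The ring $\pi_0$ of a $\Kone$-local $\E_\infty$-ring has a natural operation $\theta$, for which $\psi(a)=a^p+p\theta(a)$ is a ring endomorphism. We need three facts about it.
\begin{enumerate}
\item The free $K$-algebra on classes $z_1,\dots,z_d$ of degree zero is flat, with $\pi_0=\Z_p[\theta^jz_i: j\geq0]^\wedge_p$. The class $\theta^jz_i$ lies in the $p^j$-th symmetric power of $z_i$.
\item In $K^0(S^{2m})=\Z_p[\epsilon]/\epsilon^2$ we have $\psi(\epsilon)=p^m\epsilon$.
\item In the completed monoid algebra $K[t_1,\dots,t_r]$ of $\N^r$ we have $\psi(t_i)=t_i^p$.
\end{enumerate}
\end{recall}

The next lemma is the case that we need of the $\Kone$-local Tor spectral sequence of Blans and van Nigtevecht \cite[App.~A]{vN}. It can be proved directly modulo $p$.

\begin{lemma}\label{lem:tor}
Let $B$ be a $K$-algebra and let $M$ and $N$ be $B$-modules, all three flat. If $\pi_0M/p$ is a flat $\pi_0B/p$-module, then $M\hot_BN$ is flat, and
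\[
\pi_0(M\hot_BN)/p\cong \pi_0M/p\otimes_{\pi_0B/p}\pi_0N/p.
\]
\end{lemma}
\begin{proof}
Since $p$ is regular on $\pi_*B$ and $\pi_*M$, the Tor spectral sequence for $M\otimes_B(N/p)$ has $E^2$-page $\Tor^{\pi_*B/p}(\pi_*M/p,\pi_*N/p)$. This is concentrated on the zero line and in even degrees.
\end{proof}

We refer to the following fact as \emph{Hensel's lemma}. Let $A_0\to A$ be a map of $p$-complete, $p$-torsion-free rings that is ind-\'etale modulo $p$. Then $A_0$-algebra maps from $A$ to a $p$-complete ring $B$ correspond bijectively to $\bar A_0$-algebra maps $\bar A\to\bar B$. Derivations and Frobenius lifts extend uniquely from $A_0$ to $A$.

\begin{lemma}\label{lem:etale}
Let $B$ be a flat $K$-algebra and $C$ an ind-\'etale $\pi_0B/p$-algebra. There is a $B$-algebra $B'$, flat and with $\pi_0B'/p=C$, such that for every $B$-algebra $T$ that is flat,
\[
\Map_B(B',T)\simeq\Hom_{\pi_0B/p}(C,\pi_0T/p).
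\]
\end{lemma}
\begin{proof}
If $C$ is \'etale, lift it to an \'etale $\pi_0B$-algebra, realise this by \cite[Thm.~7.5.0.6]{HA}, and complete at $p$. The mapping space is computed by \cite[Cor.~7.5.4.6]{HA} and Hensel's lemma. The construction is therefore functorial in $C$, and the general case follows by taking a filtered colimit.
\end{proof}

\subsection{Filtered algebras}\label{ssec:fil}

Let $Q\cong\N^r$, with its componentwise order. A \emph{$Q$-filtered algebra} is a lax symmetric monoidal functor $T$ from $Q^{\mathrm{op}}$ to $K$-modules, that is, an algebra for Day convolution. Thus $T(0)$ is a $K$-algebra, and there are maps of $T(0)$-modules $T(a)\to T(b)$ for $a\geq b$. The initial filtered algebra is $K$ in weight $0$ and zero elsewhere. A map of monoids $e\colon Q\to Q'$ turns a $Q'$-filtered algebra $T$ into a $Q$-filtered algebra $e^*T=T\circ e$.

Given a map $T(0)\to B'$, the levelwise base change $T\hot_{T(0)}B'$ is a filtered algebra. Extending a map $T\to T'$ over it is the same as giving a map of $T(0)$-algebras $B'\to T'(0)$.

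For $w_1,\dots,w_d\in Q$, the free filtered algebra $F$ on classes $z_i$ of weight $w_i$ is characterised by
\[
\Map(F,T)\simeq\prod_i\Omega^\infty T(w_i).
\]
Here $F(0)$ is the free $K$-algebra on the $z_i$, and $F(a)$ is the sum of those products of symmetric powers that have total weight at least $a$. In particular, $\theta z_i\in\pi_0F(pw_i)$.

For $a\in\Z^r$, let $a_+$ be the componentwise maximum of $a$ and $0$. The Rees construction
\[
\Rees(T)=\Bigl(\bigoplus_{a\in\Z^r}T(a_+)\Bigr)^\wedge_p
\]
is a colimit-preserving symmetric monoidal functor to $K[t_1,\dots,t_r]$-modules, with the $t_i$ acting by the transition maps. For $r=1$ see \cite[\S3.1]{Rot}; the general case is a tensor power of this one. It sends $F$ to the free $K[t]$-algebra on the $z_i$.

\subsection{Spherical Witt vectors}\label{ssec:witt}

For a perfect $\F_p$-algebra $R$, Lurie \cite[Ex.~5.2.7]{Ell2} constructs a connective $p$-complete $\E_\infty$-ring $\Sph W(R)$ with mod $p$ homology $R$, such that
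\begin{equation}\label{eq:witt}
\Map(\Sph W(R),T)\simeq\Hom(R,\pi_0T/p)
\end{equation}
for every $p$-complete $\E_\infty$-ring $T$. The $K$-algebra $K\hot\Sph W(R)$ is flat, with $\pi_0=W(R)$.

Let $\Sph[R]$ and $\F_p[R]$ be the monoid algebras of the multiplicative monoid of $R$. The ring $\F_p[R]$ is perfect, so \eqref{eq:witt} gives a map $\Sph W(\F_p[R])\to\Sph[R]^\wedge_p$. It is an equivalence, as one sees on mod $p$ homology. The surjection $\F_p[R]\to R$ thus induces a natural map $\Sph[R]\to\Sph W(R)$. On $\pi_0$, it sends $b\in R$ to the Teichm\"uller lift $[b]$.

\section{Construction of the presentation}

We now prove Theorem~\ref{thm:A}. The objects are defined in \S\ref{ssec:charts}. The pushout is computed in \S\ref{ssec:pushout}, and maps out of it in \S\ref{ssec:maps}.

\subsection{Charts and their realisations}\label{ssec:charts}

Let $0\leq r\leq d$ and $Q=\N^r$. Let $w_i\in Q$ be the $i$-th basis vector if $i\leq r$, and $0$ if $r<i\leq d$. For elements $x_1,\dots,x_d$ of a ring and $a\in Q$, put $x^a=\prod_{i\leq r}x_i^{a_i}$. Thus $x^{w_i}$ is $x_i$ for $i\leq r$, and $1$ otherwise.

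\begin{definition}\label{def:chart}
A \emph{chart} is a $\theta$-algebra $A$ with ideals $I_1,\dots,I_r$, for which there exist $x_1,\dots,x_d\in A$ satisfying the following conditions.
\begin{enumerate}[label=(\roman*)]
\item The ring $\bar A$ is ind-\'etale over $\F_p[x_1,\dots,x_d]$, and $I_i=(x_i)$ for $i\leq r$.
\item For $i\leq r$, we have $\psi(x_i)=x_i^pv_i$ with $v_i\in A^\times$.
\item Let $\partial_j$ be the derivation of $A$ extending $\partial/\partial x_j$. The matrix $\zeta$ with entries
\[
\zeta_{ij}=\frac{x^{w_j}\,\partial_j\psi(x_i)}{p\,\psi(x^{w_i})}
\]
is invertible over $A$.
\end{enumerate}
We write $I^a=x^aA$. A \emph{morphism} of charts is a map of $\theta$-algebras $f\colon A\to A'$ together with a map of monoids $e\colon Q\to Q'$, such that $f(I^a)A'=I'^{\,e(a)}$ for all $a$.
\end{definition}

By (i), each $x^a$ is a nonzerodivisor in $\bar A$ and in $A$. Hence $v_i\equiv1\pmod p$. It follows that the $\zeta_{ij}$ do lie in $A$, and that $\theta(x_i)\in I^{pw_i}$. The matrix $\zeta$ describes $d\psi/p$ in the basis $dx_i/x^{w_i}$ of logarithmic differentials.

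\begin{construction}\label{con:perf}
Let $R_A$ be the colimit of $\bar A$ along the Frobenius, and let $\widetilde A=W(R_A)$. There is a unique map of $\theta$-algebras $A\to\widetilde A$ lifting $\bar A\to R_A$. Since $\bar A$ is reduced, this map is injective modulo $p$. So it is injective, with $p$-torsion-free cokernel.

The sets $\bar x^aR_A\subseteq R_A$ form a lax symmetric monoidal functor from $Q^{\mathrm{op}}$ to sets. Define a filtered algebra by
\[
\widetilde K_A(a)=\bigl(K\hot\Sph W(R_A)\bigr)\hot_{\Sph[R_A]}\Sigma^\infty_+(\bar x^aR_A).
\]
This does not depend on the coordinates, and it is functorial: a morphism $(f,e)$ induces $\widetilde K_A\to e^*\widetilde K_{A'}$.
\end{construction}

\begin{lemma}\label{lem:perf}
Each $\widetilde K_A(a)$ is flat, and $\pi_0\widetilde K_A(a)\to\pi_0\widetilde K_A(0)=\widetilde A$ is an isomorphism onto $x^a\widetilde A$.
\end{lemma}
\begin{proof}
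The element $\bar x^a$ is a nonzerodivisor in $R_A$, so $\bar x^aR_A$ is a free $R_A$-set on one generator. Hence $\widetilde K_A(a)$ is free of rank one over $\widetilde K_A(0)$, and its generator maps to the nonzerodivisor $[\bar x^a]$. For $i\leq r$, iterating condition (ii) in $\widetilde A$ gives
\[
x_i=\psi^{-k}(x_i)^{p^k}\prod_{j=1}^k\psi^{-j}(v_i)^{p^{j-1}}.
\]
As $k\to\infty$, the first factor tends to $[\bar x_i]$, and the product converges to a unit because $v_i\equiv1\pmod p$.
\end{proof}

\begin{definition}
A \emph{realisation} of a chart $A$ is a map of $Q$-filtered algebras $T\to\widetilde K_A$ such that each $T(a)$ is flat and $\pi_0T(a)$ maps isomorphically onto $I^a\subseteq x^a\widetilde A$. A morphism of realisations over a morphism of charts $(f,e)$ is a commutative square
\begin{equation}\label{eq:square}
\begin{tikzcd}
T \arrow[r] \arrow[d] & e^*T' \arrow[d]\\
\widetilde K_A \arrow[r] & e^*\widetilde K_{A'}.
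\end{tikzcd}
\end{equation}
\end{definition}

\subsection{The pushout}\label{ssec:pushout}

Until the proof of Theorem~\ref{thm:A}, we fix a chart $A$ and coordinates $x_1,\dots,x_d$.

\begin{construction}\label{con:pres}
Let $F$ be the free filtered algebra on classes $z_i$ of weight $w_i$. Map $\Z_p[x_1,\dots,x_d]$ to $\pi_0F(0)$ by $x_i\mapsto z_i$. Lemma~\ref{lem:etale} provides an $F(0)$-algebra $B'$ with
\[
\pi_0B'=A\hot_{\Z_p[x]}\pi_0F(0).
\]
Put $F_1=F\hot_{F(0)}B'$. By Lemma~\ref{lem:tor}, each $F_1(a)$ is flat, with $\pi_0F_1(a)=A\hot_{\Z_p[x]}\pi_0F(a)$. This module contains $I^a$.

Let $g_i\in I^{pw_i}$ be the element $\theta(x_i)$, computed in the $\theta$-algebra $A$, and put
\[
\rho_i=\theta z_i-g_i\in\pi_0F_1(pw_i).
\]
Let $F_0$ be the free filtered algebra on classes $y_i$ of weight $pw_i$. Define $\rho\colon F_0\to F_1$ by $y_i\mapsto\rho_i$, and $F_0\to K$ by $y_i\mapsto0$. Let $S$ be the pushout of these two maps.
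\end{construction}

Let $\cR$ be the $p$-completion of $\bigoplus_{a\in\Z^r}I^{a_+}$. Writing $z_i$ for the element $x_i$ placed in weight $w_i$, we have
\[
\cR=A\hot_{\Z_p[x]}\Z_p[t,z],\qquad x_i\mapsto t^{w_i}z_i.
\]
So $\bar\cR$ is ind-\'etale over $\F_p[t,z]$, and in particular flat over $\F_p[t]$. By Recollection~\ref{rec:theta},
\[
\pi_0\Rees(F_1)=\cR[\theta^jz_i:j\geq1]^\wedge_p .
\]

\begin{lemma}\label{lem:triangular}
The elements $\theta^j\rho_i$, for $j\geq0$ and $1\leq i\leq d$, are polynomial generators of $\pi_0\Rees(F_1)/p$ over $\bar\cR$.
\end{lemma}
\begin{proof}
Put $B_j=\cR[\theta^kz_i:1\leq k\leq j,\ 1\leq i\leq d]^\wedge_p$, so that $B_0=\cR$. We have $\psi(t_i)=t_i^p$ and $\psi(\theta^kz_i)=(\theta^kz_i)^p+p\,\theta^{k+1}z_i$. Thus $\psi$ maps $\Z_p[t,z]$ into $B_1$. By Hensel's lemma, applied to $B_1$ and to the whole ring, it maps $\cR$ into $B_1$. It follows that $\psi(B_j)\subseteq B_{j+1}$. The quotient of $\pi_0\Rees(F_1)$ by $B_{j+1}$ is $p$-torsion-free, so also $\theta(B_j)\subseteq B_{j+1}$.

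We claim that $\theta^j\rho_i=\theta^{j+1}z_i+b$ for some $b\in B_j$. This holds for $j=0$. If it holds for $j$, then
\[
\theta^{j+1}\rho_i=\theta^{j+2}z_i+\theta(b)-\sum_{k=1}^{p-1}\frac1p\binom pk(\theta^{j+1}z_i)^kb^{p-k},
\]
so it holds for $j+1$. The new elements are therefore obtained from the old generators by a triangular substitution.
\end{proof}

\begin{proposition}\label{prop:homotopy}
Each $S(a)$ is flat, and the composite $I^a\to\pi_0F_1(a)\to\pi_0S(a)$ is an isomorphism.
\end{proposition}
\begin{proof}
We have $\Rees(S)=\Rees(F_1)\hot_{\Rees(F_0)}K[t]$. The ring $\pi_0\Rees(F_0)/p$ is $\F_p[t][\theta^jy_i]$, and $\theta^jy_i$ maps to $\theta^j\rho_i$. By Lemma~\ref{lem:triangular},
\[
\pi_0\Rees(F_1)/p\cong\bar\cR\otimes_{\F_p[t]}\pi_0\Rees(F_0)/p,
\]
which is a flat $\pi_0\Rees(F_0)/p$-module. Lemma~\ref{lem:tor} shows that $\Rees(S)$ is flat, and that $\cR\to\pi_0\Rees(S)$ is an isomorphism modulo $p$. Both sides are complete and torsion-free, so it is an isomorphism. Now pass to the summand of weight $a$.
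\end{proof}

\subsection{Maps out of the presentation}\label{ssec:maps}

For every filtered algebra $T$, the presentation gives a fibre sequence
\begin{equation}\label{eq:fibre}
\Map(S,T)\to\Map(F_1,T)\xrightarrow{\ \rho^*\ }\prod_i\Omega^\infty T(pw_i).
\end{equation}

\begin{lemma}\label{lem:tangent}
Let $T$ be a $Q$-filtered algebra with all $T(a)$ flat, and let $f\colon A\to B=\pi_0T(0)$ be a map of $\theta$-algebras. Suppose that each $f(x^a)$ is a nonzerodivisor, and that $\pi_0T(a)\to B$ is an isomorphism onto $f(x^a)B$.
\begin{enumerate}
\item The components of $\Map(F_1,T)$ correspond to the ring maps $h\colon A\to B$ with $h(x_i)\in f(x^{w_i})B$. Each of them maps by an equivalence to a component of $\prod_i\Omega^\infty T(w_i)$.
\item The map $\rho^*$ sends the component of $f$ to the component of zero.
\item For $m\geq1$, identify $\pi_{2m}$ of these two components with $B^d$, using Bott periodicity and the generators $f(x^{w_i})$ and $f(\psi(x^{w_i}))$ respectively. Then $\rho^*$ induces
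\[
\eta\longmapsto p^{m-1}\psi(\eta)-f(\zeta)\,\eta .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:etale} and Hensel's lemma, $\Map(F_1,T)\to\Map(F,T)$ is a covering space. Its fibre is the set of ring maps $A\to B$ with the given values on the $x_i$. The components of $\Map(F,T)$ are simply connected, which proves (a).

The maps $\pi_0T(a)\to B$ are injective, so we may compute in $B$. There $\rho_i$ has image $\theta(f(x_i))-f(\theta x_i)=0$. This proves (b).

A class in $\pi_{2m}$ at $f$ is represented by a map $F_1\to T^{S^{2m}}$, and $\pi_0T(0)^{S^{2m}}=B[\epsilon]/\epsilon^2$ with $\psi(\epsilon)=p^m\epsilon$. Such a map sends $z_i$ to $f(x_i)+\epsilon\xi_i$, where $\xi_i=f(x^{w_i})\eta_i$. By Hensel's lemma, it sends $g_i$ to $f(g_i)+\epsilon\sum_jf(\partial_jg_i)\xi_j$. Moreover,
\[
\theta(b+\epsilon\xi)=\theta(b)+\epsilon\bigl(p^{m-1}\psi(\xi)-b^{p-1}\xi\bigr).
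\]
Since $x_i^{p-1}\delta_{ij}+\partial_jg_i=\partial_j\psi(x_i)/p$, the coefficient of $\epsilon$ in the image of $\rho_i$ is
\[
p^{m-1}\psi(\xi_i)-\sum_jf\bigl(\partial_j\psi(x_i)/p\bigr)\,\xi_j.
\]
Dividing by $f(\psi(x^{w_i}))$ gives the formula in (c).
\end{proof}

By Lemma~\ref{lem:perf}, we may apply this to $T=\widetilde K_A$ and the inclusion $A\to\widetilde A$. Part (b) and \eqref{eq:fibre} give a map $S\to\widetilde K_A$ inducing that inclusion. We fix one. By Proposition~\ref{prop:homotopy}, it makes $S$ a realisation of $A$.

\begin{proposition}\label{prop:rigid}
Let $(f,e)\colon A\to A'$ be a morphism of charts, and let $T'$ be a realisation of $A'$. The space of morphisms of realisations $S\to T'$ over $(f,e)$ is contractible.
\end{proposition}
\begin{proof}
Put $T_0=e^*T'$ and $T_1=e^*\widetilde K_{A'}$. Both satisfy the hypotheses of Lemma~\ref{lem:tangent}, with $B=A'$ and $B=\widetilde{A'}$ respectively. The space in question is the fibre of $\Map(S,T_0)\to\Map(S,T_1)$ over the composite $g\colon S\to\widetilde K_A\to T_1$.

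Let $X$ and $Y$ be the fibres of
\[
\Map(F_1,T_0)\to\Map(F_1,T_1)\qquad\text{and}\qquad\Map(F_0,T_0)\to\Map(F_0,T_1)
\]
over the points determined by $g$. By \eqref{eq:fibre}, our space is a fibre of $\rho^*\colon X\to Y$. We show that this map is an equivalence.

Both displayed maps are injective on components, and the relevant components are hit, by that of $f$ and by that of zero. Both are injective on even homotopy groups, and the odd homotopy groups vanish. Hence $X$ and $Y$ are connected and have no even homotopy groups. Put $C=\widetilde{A'}/A'$. By Lemma~\ref{lem:tangent}(c), the map $\pi_{2m-1}X\to\pi_{2m-1}Y$ is
\[
p^{m-1}\psi-f(\zeta)\colon C^d\to C^d .
\]

The module $C$ is $p$-complete and torsion-free, so it suffices to prove bijectivity modulo $p$. We have $C/p=R_{A'}/\bar A'$. The matrix $f(\zeta)$ is invertible over $A'$, so $f(\zeta)^{-1}\psi$ sends $(\bar A'^{1/p^k}/\bar A')^d$ into $(\bar A'^{1/p^{k-1}}/\bar A')^d$. This operator is therefore locally nilpotent on $(C/p)^d$, and $p^{m-1}f(\zeta)^{-1}\psi-1$ is bijective for every $m\geq1$.
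\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
For (a), take $K_A=S$. For (b), let $T$ be any realisation of $A$. Proposition~\ref{prop:rigid} gives a map $S\to T$ over $\widetilde K_A$. It is an isomorphism on homotopy groups in each weight, hence an equivalence. So Proposition~\ref{prop:rigid} holds with any realisation as the source. This says that the forgetful functor is fully faithful, and it is essentially surjective by (a).
\end{proof}

\begin{remark}\label{rmk:adams}
Let $\Gamma\subset\Z_p^\times$ be the dense subgroup generated by the roots of unity and by $1+p$, or by $5$ if $p=2$. We give it the discrete topology. It acts on the $\E_\infty$-ring $K$ by Adams operations \cite{GH}, and hence on the $\infty$-category of filtered $K$-algebras. As $\widetilde K_A$ is base changed from the sphere, it has a natural semilinear $\Gamma$-action.

So $\Gamma$ acts on the $\infty$-category of realisations, and the equivalence of Theorem~\ref{thm:A}(b) is equivariant for the trivial action on charts. Consequently $K_A$ has a natural semilinear $\Gamma$-action. Any equivariant functorial family of realisations is canonically and equivariantly equivalent to this one.
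\end{remark}

\section{Extension across the boundary}

The goal of this section is Theorem~\ref{thm:B}. We review Lurie's theorem in \S\ref{ssec:lurie}. In \S\ref{ssec:ord} we show that on the ordinary locus his sheaf gives rise to realisations in the above sense. The extension is constructed in \S\ref{ssec:sheaf}.

\subsection{Review of Lurie's theorem}\label{ssec:lurie}

Fix $n\geq2$ and put $d=n-1$. Let $\bG$ be a $p$-divisible group of height $n$ and dimension one on a formal stack. We call it \emph{versal} if, over the completed strict local ring at each closed point, it is the universal deformation of its special fibre. A morphism of versal pairs is a map of stacks together with an isomorphism of $p$-divisible groups over the source. The underlying map is then \'etale.

\begin{theorem}[Lurie; {\cite[Thms.~3.4.1 and 6.4.6]{Ell2}, \cite[Thm.~8.1.4]{BL}, \cite{Dav}}]\label{thm:lurie}
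To each affine versal pair $(\Spf A,\bG)$ there is functorially attached an even, weakly periodic $\E_\infty$-ring $E=\Otop(\Spf A)$, together with a $p$-divisible group over $E$ that lifts $\bG$. We have $\pi_0E=A$, and the formal group of $E$ is the formal completion of $\bG$. The functor $\Otop$ extends to a hypercomplete \'etale sheaf on all versal pairs.
\end{theorem}

The ring $E$ is Lurie's oriented deformation ring, and the $p$-divisible group over it is the base change of the universal spectral deformation. We use only one consequence of its existence, which is part of the definition in \cite[\S2]{Ell2}. For each finite abelian $p$-group $M$ there is an $E$-algebra $E_M$, finite projective as a module, with
\[
\Spec\pi_0E_M=\Hom(M,\bG).
\]
It is functorial in $M$ and in $(A,\bG)$.

\subsection{The ordinary locus}\label{ssec:ord}

A formal group is \emph{ordinary} if it has height one at every point in characteristic $p$. In the next two lemmas, $(\Spf A,\bG)$ is an affine versal pair with ordinary formal group, and $E=\Otop(\Spf A)$. Thus $E$ is $\Kone$-local, and there is a connected--\'etale sequence $\bG^\circ\to\bG\to\bG^\et$.

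\begin{recall}[Serre--Tate coordinates; {\cite[Appendix]{Mes}, \cite{Kat}}]\label{rec:st}
The completed strict local ring at a closed point is $W(\overline\F_p)[[q_1-1,\dots,q_d-1]]$. Over it, $\bG$ is the extension $\bG_q$ of $(\Q_p/\Z_p)^d$ by $\mu_{p^\infty}$ with Kummer parameters $q_i$. We have $\bG_q/\mu_p\cong\bG_{q^p}$. A splitting of $\bG_q[p^k]\to(\Z/p^k)^d$ is a choice of a $p^k$-th root of each $q_i$.
\end{recall}

\begin{lemma}\label{lem:canonical}
There is exactly one Frobenius lift $\psi$ on $A$ for which the relative Frobenius of $\bG$ modulo $p$ lifts to a homomorphism $\bG\to\psi^*\bG$. It is the power operation on $\pi_0E$. The map $d\psi/p\colon\psi^*\Omega^1_A\to\Omega^1_A$ is an isomorphism.
\end{lemma}
\begin{proof}
The rings $E_M$ are $\Kone$-local, so their $\pi_0$ carry Frobenius lifts, natural in $M$ and compatible with the power operation $\psi$ on $\pi_0E$. Taking $M=\Z/p^k$ gives maps $\bG[p^k]\to\psi^*\bG[p^k]$ that lift the relative Frobenius. By naturality for the diagonal $M\to M\times M$, they are homomorphisms. By naturality for $\Z/p^{k+1}\to\Z/p^k$, they are compatible as $k$ varies. So the power operation has the stated property.

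For any $\psi$ with this property, the homomorphism $\bG\to\psi^*\bG$ is an isogeny with connected kernel of rank $p$. That kernel must be $\bG^\circ[p]$. Hence $\psi^*\bG\cong\bG/\bG^\circ[p]$ as deformations of the Frobenius twist. By versality this determines $\psi$ on each completed strict local ring, and so on $A$. By Recollection~\ref{rec:st} we have $\psi(q_i)=q_i^p$. Thus $d\psi/p$ fixes the basis $dq_i/q_i$, and is invertible at every closed point.
\end{proof}

We call $\psi$ the \emph{canonical Frobenius}. By uniqueness, it commutes with all morphisms of ordinary versal pairs.

The next lemma is a spectral form of the familiar fact that splitting the connected--\'etale sequence produces a perfect scheme; compare the Igusa varieties of Caraiani and Scholze \cite{CS}.

\begin{lemma}\label{lem:tildeE}
There is a $p$-complete, even, weakly periodic $E$-algebra $\widetilde E$, functorial in $(A,\bG)$, such that $\pi_0\widetilde E$ is $p$-torsion-free and $\pi_0\widetilde E/p$ is the perfection of $\bar A$.
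\end{lemma}
\begin{proof}
Let $M_k=(p^{-k}\Z/\Z)^d$ and $H_k=\mathrm{Aut}(M_k)$. Let $Y_k\subseteq\Hom(M_k,\bG)$ be the open and closed subscheme where the induced map $M_k\to\bG^\et[p^k]$ is an isomorphism. Let $E_{Y_k}$ be the corresponding factor of $E_{M_k}$.

Let $Z_k$ be the scheme of splittings of $\bG[p^k]\to\bG^\et[p^k]$. It is a torsor under $\Hom(\bG^\et[p^k],\bG^\circ[p^k])$, so it is finite locally free over $A$. The map $Y_k\to Z_k$ is an $H_k$-torsor. By Galois descent, $E^{(k)}=(E_{Y_k})^{hH_k}$ has homotopy groups $\cO(Z_k)\otimes_A\pi_*E$.

The inclusions $M_k\subset M_{k+1}$ and the restrictions $H_{k+1}\to H_k$ give maps $E^{(k)}\to E^{(k+1)}$. Let $\widetilde E$ be the $p$-completion of their colimit. This is functorial in $(A,\bG)$.

It remains to identify $C_k=\cO(Z_k)/p$. By Recollection~\ref{rec:st}, its base change to the completed strict local ring $\overline\F_p[[q_i-1]]$ is $\overline\F_p[[q_i^{1/p^k}-1]]$. So $c^{p^k}\in\bar A$ for every $c\in C_k$, because this can be tested on those rings. The resulting map of finite $\bar A$-algebras $C_k\to\bar A^{1/p^k}$ is an isomorphism, by the same test. These isomorphisms are compatible as $k$ varies, so $\colim C_k$ is the perfection of $\bar A$.
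\end{proof}

To pass between $K$-algebras and rings with a given formal group, we use the following construction.

\begin{recall}[see \cite{Beh}]\label{rec:igusa}
Let $G$ be an ordinary formal group over a $p$-complete, $p$-torsion-free ring $A$. Isomorphisms $\Gm\cong G$ over $p$-complete $A$-algebras are classified by a ring $V$. It is the completed union of finite Galois extensions of $A$ with groups $(\Z/p^j)^\times$.

If $E$ is a $p$-complete, even, weakly periodic $\E_\infty$-ring with $\pi_0E=A$ and formal group $G$, then $K\hot E$ is flat with $\pi_0=V$. The Adams operations on $K$ induce the Galois action of $\Z_p^\times$ on $V$; we normalise that action by this requirement.
\end{recall}

\begin{lemma}\label{lem:descent}
Let $A$, $G$ and $V$ be as above. Let $T$ be a flat $K$-algebra with a semilinear $\Gamma$-action and an equivariant isomorphism $\pi_0T\cong V$. Then $T^{h\Gamma}$ is even and weakly periodic, with $\pi_0=A$ and formal group $G$. If $T=K\hot E$, then $E\to T^{h\Gamma}$ is an equivalence.
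\end{lemma}
\begin{proof}
The tautological isomorphism $\Gm\cong G$ over $V$ identifies $\pi_{2t}T$ equivariantly with $V\otimes_A\omega^{\otimes t}$. Modulo $p^k$ this is a discrete $\Z_p^\times$-module. By Galois descent its continuous cohomology is $\omega^{\otimes t}/p^k$, concentrated in degree zero. On discrete $p$-power torsion modules, $\Z_p^\times$ and $\Gamma$ have the same cohomology.

Passing to the limit over $k$, the homotopy fixed point spectral sequence is concentrated on the zero line, and $\pi_{2t}T^{h\Gamma}=\omega^{\otimes t}$. This also proves the last claim. Over $V$, both $G$ and the formal group of $T^{h\Gamma}$ are identified with $\Gm$. The resulting isomorphism between them is $\Gamma$-invariant, so it is defined over $V^\Gamma=A$.
\end{proof}

\subsection{Construction of the sheaf}\label{ssec:sheaf}

\begin{definition}\label{def:datum}
A \emph{boundary datum} consists of a formal stack $\fX$, a relative normal crossings divisor $D\subset\fX$, a one-dimensional formal group $G$ on $\fX$, and a versal $p$-divisible group $\bG$ on $\fX^\circ=\fX\setminus D$ whose formal completion is identified with $G$. We impose two conditions.
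\begin{enumerate}[label=(\roman*)]
\item The ordinary locus $\fX^\ord$ of $G$ contains $D$.
\item Let $\Spf A\to\fX^\ord$ be \'etale, with $D$ cut out by $q\in A$. Then the canonical Frobenius of $A[1/q]^\wedge_p$ preserves the subring $A$, and it sends $q$ into $q^pA^\times$.
\end{enumerate}
A \emph{morphism} is a map $f\colon\fX\to\fX'$ for which the ideal of $f^*D'$ locally contains a power of the ideal of $D$, together with compatible isomorphisms $G\cong f^*G'$ over $\fX$ and $\bG\cong f^*\bG'$ over $\fX^\circ$. The \'etale topology is generated by the \'etale covers of $\fX$, with the induced data.
\end{definition}

Condition (ii) can be checked on an \'etale cover. We call a datum \emph{small} if it has the following form.
\begin{itemize}[itemsep=1pt]
\item The stack $\fX=\Spf A$ is affine, connected and ordinary.
\item There are \'etale coordinates $x_1,\dots,x_d$ such that $D$ is cut out by $x_1\cdots x_r$.
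\item For $i\leq r$, the locus $x_i=0$ is nonempty and connected.
\end{itemize}
Every ordinary datum has an \'etale cover by small ones. For a small datum, $A$ is a regular domain and $x_1,\dots,x_r$ are prime elements. The ideals $I_i=(x_i)$ are intrinsic up to order, and we take $Q$ to be the free commutative monoid on them.

\begin{lemma}\label{lem:chart}
For a small datum, the ring $A$ with its canonical Frobenius and the ideals $I_i$ is a chart. This defines a functor from small data to charts.
\end{lemma}
\begin{proof}
For $i\leq r$, the element $\psi(x_i)$ divides $(x_1\cdots x_r)^p$, so it is a unit times a monomial. Reducing modulo $p$ shows that the monomial is $x_i^p$. This is condition (ii) of Definition~\ref{def:chart}.

For condition (iii), we show that $\det\zeta$ is a unit in $\bar A$. By Lemma~\ref{lem:canonical}, it has no zeros outside $D$. By the principal ideal theorem, it is enough to see that it does not vanish identically on a component of $D$ modulo $p$, say on $\bar D_1=\Spec\bar A/x_1$.

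On $\bar D_1$, the first column of $\zeta$ is $(1,0,\dots,0)$. So at the generic point, $\det\zeta$ is a unit times the coefficient of $dx_2\wedge\dots\wedge dx_d$ in the form
\[
\bigwedge_{i=2}^d\bigl(x_i^{p-1}dx_i+d\,\theta(x_i)\bigr)\in\Omega^{d-1}_{\bar D_1}.
\]
Each factor is closed, so this form differs from $(x_2\cdots x_d)^{p-1}dx_2\wedge\dots\wedge dx_d$ by an exact form. By the Cartier isomorphism, the latter is not exact over the function field of $\bar D_1$. So our form is nonzero. (This is the usual argument that a Frobenius lift splits the Cartier operator; see \cite{BTLM}. For $d=1$ there is nothing to prove.)

A morphism of small data commutes with $\psi$, because it does so away from $D$. It pulls each $x'_j$, for $j\leq r'$, back to a divisor of a power of $x_1\cdots x_r$, hence to a unit times a unique monomial. The exponents define the map of monoids.
\end{proof}

\begin{construction}\label{con:ord}
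For a small datum, let $V$ be the ring of Recollection~\ref{rec:igusa}. The Frobenius lift extends uniquely to $V$. With the ideals $I_iV$ and the same coordinates, $V$ is again a chart. It is functorial in the datum, and $\Z_p^\times$ acts on it by automorphisms.

The group $\Gamma$ therefore acts on $K_V$ in two commuting ways, through $V$ and as in Remark~\ref{rmk:adams}. Using the diagonal action, put
\[
\Oord(\Spf A)=K_V(0)^{h\Gamma}.
\]
By Lemma~\ref{lem:descent}, this is a presheaf of $\Kone$-local, even, weakly periodic $\E_\infty$-rings on small data, with $\pi_0=A$ and formal group $G$.

Its homotopy presheaves $\omega^{\otimes t}$ are sheaves with no higher cohomology on affines. By induction on the Postnikov tower, it satisfies \'etale hyperdescent. Small data form a basis, so by the comparison lemma \cite[App.~A]{Aok} it extends uniquely, by right Kan extension, to a hypercomplete sheaf on all ordinary boundary data. We denote the extension by $\Oord$ as well. Its values are $\Kone$-local.
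\end{construction}

\begin{proposition}\label{prop:compare}
On ordinary data with $D=\emptyset$, there is an equivalence of sheaves of $\E_\infty$-rings $\Otop\simeq\Oord$, inducing the identity on $\pi_0$ and on formal groups.
\end{proposition}
\begin{proof}
Both sides are hypercomplete, so it suffices to construct the equivalence on small data. Let $E=\Otop(\Spf A)$, and let $\widetilde E$ be as in Lemma~\ref{lem:tildeE}. By Recollection~\ref{rec:igusa}, both $K\hot E$ and $K\hot\widetilde E$ are flat. The first has $\pi_0=V$. Since $\bar V$ is ind-\'etale over $\bar A$, the second has
\[
\pi_0(K\hot\widetilde E)/p=\bar V\otimes_{\bar A}R_A=R_V.
\]
By \eqref{eq:witt}, this identification is induced by a unique map $\Sph W(R_V)\to K\hot\widetilde E$. Its $K$-linear extension $\widetilde K_V\to K\hot\widetilde E$ is an equivalence. By uniqueness, it is natural in the datum and equivariant for the diagonal action of $\Gamma$ on the source.

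We obtain a natural, $\Gamma$-equivariant map $K\hot E\to\widetilde K_V$. By Lemma~\ref{lem:canonical} and Hensel's lemma, the power operation on $\pi_0(K\hot E)=V$ is the Frobenius lift of Construction~\ref{con:ord}. So the map on $\pi_0$ is the unique map of $\theta$-algebras $V\to\widetilde V$ lifting $\bar V\to R_V$. In other words, $K\hot E$ is a realisation of the chart $V$, with $Q=0$.

Theorem~\ref{thm:A}(b) and Remark~\ref{rmk:adams} now give a natural, equivariant equivalence $K\hot E\simeq K_V$, which is the identity on $\pi_0$. Take homotopy fixed points and apply Lemma~\ref{lem:descent}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The open substacks $\fX^\circ$ and $\fX^\ord$ are functorial in the datum, and they cover $\fX$. Using Proposition~\ref{prop:compare} for the bottom map, define $\Otop(\fX)$ by the pullback
\[
\begin{tikzcd}
\Otop(\fX) \arrow[r] \arrow[d] & \Oord(\fX^\ord) \arrow[d]\\
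\Otop(\fX^\circ) \arrow[r] & \Oord(\fX^\circ\cap\fX^\ord),
\end{tikzcd}
\]
where the bottom left term is Lurie's. The three given terms are hypercomplete sheaves in $\fX$, so the pullback is one too. If $D=\emptyset$, the right vertical map is an equivalence, which gives (a). In general its fibre is $\Kone$-local, which gives (c).

If $\fX$ is ordinary, the bottom map is an equivalence and $\Otop(\fX)\simeq\Oord(\fX)$. Thus, on both members of the cover, the homotopy sheaves are the $\omega^{\otimes t}$ in degrees $2t$ and the formal group is $G$. These identifications agree on the overlap by Proposition~\ref{prop:compare}. We get a descent spectral sequence
\begin{equation}\label{eq:ss}
\mathrm{H}^s(\fX,\omega^{\otimes t})\Rightarrow\pi_{2t-s}\Otop(\fX).
\end{equation}
For affine $\fX$ it is concentrated on the zero line, and (b) follows.
\end{proof}

\section{Topological automorphic forms}\label{sec:taf}

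It remains to verify the conditions of Definition~\ref{def:datum} for Shimura stacks. We recall the facts about their compactifications in \S\ref{ssec:lan}, and extend the canonical Frobenius in \S\ref{ssec:frob}.

\subsection{Review of Lan's compactification}\label{ssec:lan}

\begin{notation}\label{not:sh}
Let $L$ be an imaginary quadratic field in which $p=u\bar u$ splits. Fix a hermitian $L$-vector space of signature $(1,n-1)$ with a lattice that is self-dual at $p$, and let $\mathrm{GU}$ be its similitude group. Let $H\subset\mathrm{GU}(\mathbf{A}^{p,\infty})$ be a compact open subgroup.

Let $\Sh_H$ be the associated Shimura stack over $\Z_p=\cO_{L,u}$. It classifies $n$-dimensional abelian schemes $\cA$ with an $\cO_L$-action of signature $(1,n-1)$, a compatible prime-to-$p$ polarisation $\lambda$, and a level $H$ structure.

We have $\cA[p^\infty]=\cA(u)\times\cA(\bar u)$. The group $\bG=\cA(u)$ has height $n$ and dimension one, and it is versal on the $p$-completion of $\Sh_H$. By definition, $\TAF_H$ is the value of Lurie's sheaf on this pair \cite[Chs.~7 and 8]{BL}.
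\end{notation}

Behrens and Lawson allow, more generally, an action of a central simple $L$-algebra. In signature $(1,n-1)$ an isotropic submodule can exist only if that algebra is split. So their other stacks have no cusps, and the split case reduces to ours by Morita equivalence.

\begin{theorem}[{\cite[Thm.~6.4.1.1 and Prop.~6.4.3.4]{Lan}}; see \cite{Lar} for $n=3$]\label{thm:lan}
There is a smooth proper Deligne--Mumford stack $\Shb_H$ over $\Z_p$ that contains $\Sh_H$ as the complement of a relative normal crossings divisor $D$. It is an algebraic space if $H$ is neat. It has the following properties.
\begin{enumerate}
\item The universal abelian scheme extends to a semi-abelian scheme $\cA$ with $\cO_L$-action. Its fibres are abelian exactly over $\Sh_H$.
\item Let $\cA'$ be a semi-abelian scheme over an irreducible normal Noetherian $\Z_p$-scheme $Z$. Suppose that on a dense open subscheme it is identified with the pullback of $\cA$ along a map to $\Sh_H$. Then this map extends uniquely to $Z\to\Shb_H$, and $\cA'$ is the pullback of $\cA$.
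\item If $g^{-1}H'g\subseteq H$, the Hecke map $\Sh_{H'}\to\Sh_H$ extends to the compactifications. So does the associated prime-to-$p$ quasi-isogeny of universal families.
\end{enumerate}
\end{theorem}

For general Shimura data, Lan's compactification depends on cone decompositions, and (b) requires certain valuations of periods to lie in a common cone. In signature $(1,n-1)$, the cone at each cusp is a half-line. So there is no choice, and the requirement is automatic. The polarisation and the $\cO_L$-action in his statement of (b) extend from the dense open subscheme by normality.

\subsection{Extension of the canonical Frobenius}\label{ssec:frob}

Let $\fX$ be the $p$-completion of $\Shb_H$. Over $\fX$, the formal completion $\widehat\cA$ has an action of $\cO_L\otimes\Z_p=\Z_p\times\Z_p$. Let $G$ be its $u$-summand. This is a one-dimensional formal group extending the formal completion of $\bG$.

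\begin{proposition}\label{prop:sh}
The quadruple $(\fX,D,G,\bG)$ is a boundary datum.
\end{proposition}
\begin{proof}
At a geometric point of $D$ in characteristic $p$, the fibre of $\cA$ is an extension of an abelian variety $B$ by a nonzero torus. The character group of the torus is a torsion-free $\cO_L$-module, so its formal completion has a nonzero $u$-summand. This summand is all of $G$, so $G$ has height one. That is condition (i).

We note that $\widehat\cA$ is of multiplicative type at every point of $\fX^\ord$. At an interior point, $\cA(u)$ is ordinary and $\cA(\bar u)$ is its Cartier dual. At a boundary point, the $u$-part of the Lie algebra of $B$ is zero. Hence $B(u)$ is \'etale, and $B(\bar u)$ has dimension equal to its height, so it is multiplicative.

For condition (ii), we may work on a small $\Spf A\to\fX^\ord$ that is the completion of an affine scheme \'etale over $\Shb_H$. So we have a map $\Spec A\to\Shb_H$. Put $q=x_1\cdots x_r$. The subgroup $\widehat\cA[p]$ is finite locally free of rank $p^n$ over $\Spf A$, and modulo $p$ it is the kernel of the Frobenius. By Grothendieck's existence theorem, it algebraises to an $\cO_L$-stable finite flat subgroup $C\subset\cA$ over $\Spec A$. The quotient $\cA'=\cA/C$ is a semi-abelian scheme \cite[\S3.4.3]{Lan}.

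We claim that over $A[1/q]$ it defines a point of $\Sh_H$.
\begin{itemize}[itemsep=1pt]
\item The Weil pairing gives a homomorphism from $C$ to its Cartier dual, which is \'etale. It vanishes at the points of characteristic $p$, where $C$ is connected. Its vanishing locus is open and closed, so it vanishes everywhere. Thus $C$ is maximal isotropic in $\cA[p]$, and $p\lambda$ descends to a prime-to-$p$ polarisation of $\cA'$.
\item The $\cO_L$-action descends to $\cA'$, and the level structure is transported along $\cA\to\cA'$.
\item Modulo $p$, the resulting object is the Frobenius pullback of $\cA$. The signature is locally constant, so it is $(1,n-1)$.
\end{itemize}

Theorem~\ref{thm:lan}(b) gives a map $h\colon\Spec A\to\Shb_H$ classifying $\cA'$. Modulo $p$, it agrees with the original map precomposed with the Frobenius. Indeed, it does so on a dense open subscheme, the source is normal, and the target is separated. Since $\Spf A\to\fX$ is \'etale, the completion of $h$ lifts uniquely to a Frobenius lift $\psi\colon A\to A$. Away from $D$, the quotient map $\cA\to\cA'$ induces a lift $\bG\to\psi^*\bG$ of the relative Frobenius. By Lemma~\ref{lem:canonical}, $\psi$ extends the canonical Frobenius.

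Finally, the ideal of $h^*D$ agrees with $(\psi(q))$ modulo every power of $p$, so the two are equal. The fibres of $\cA'$ are abelian exactly where those of $\cA$ are. So $\psi(q)$ and $q$ have the same zero set in $\Spec A$, and $\psi(q)$ is a unit times a monomial in $x_1,\dots,x_r$. Reducing modulo $p$ shows that the monomial is $q^p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Apply Theorem~\ref{thm:B} to the datum of Proposition~\ref{prop:sh}, and put $\Taf_H=\Otop(\fX)$. Restriction to $\fX^\circ$ gives the map to $\TAF_H$.

By Theorem~\ref{thm:lan}(c), the Hecke maps are morphisms of boundary data: a prime-to-$p$ quasi-isogeny induces isomorphisms on $G$ and $\bG$, and it preserves the locus of abelian fibres. The isomorphisms between composites of Hecke maps extend uniquely from the interior, by normality and separatedness. This gives the naturality in (a). The fibre of $\Taf_H\to\TAF_H$ is $\Kone$-local, hence $\mathrm{K}(h)$-acyclic for $h\geq2$.

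Part (b) is \eqref{eq:ss}, combined with the theorem on formal functions for the proper stack $\Shb_H$.

Now let $H$ be neat. Then $\Shb_H$ is a proper algebraic space of relative dimension $n-1$. The groups in (b) are finitely generated over $\Z_p$ and vanish for $s\geq n$, so each $\pi_k\Taf_H$ is finitely generated.

The values of $\Otop$ on affines are complex orientable, with formal groups of height at most $n$. So they are $E(n)$-local, and so is their limit $\Taf_H$. If $W$ is a finite $p$-local spectrum of type $n+1$, it follows that $W\otimes\Taf_H=0$. Therefore
\[
W\otimes\taf_H\simeq\Sigma^{-1}W\otimes\tau_{<0}\Taf_H.
\]
The left side is bounded below and has finite homotopy groups in each degree. The right side is bounded above. So the total homotopy is finite.

The height $n$ locus of $\Sh_H$ is nonempty \cite[Ch.~14]{BL}. Evaluating on an affine that meets it gives a ring map from $\taf_H$ to a ring with nonzero $\mathrm{K}(n)$-homology. So if $W$ has type $n$, then $W\otimes\taf_H$ has nonzero $\mathrm{K}(n)$-homology, and its homotopy cannot be finite. Thus $\taf_H$ is fp of type $n$.
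\end{proof}

\end{document}
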